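# The asymptotically sharp gap for critical exponents in quaternionic hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corlette proved in 1990 that a discrete subgroup of $\mathrm{Sp}(n,1)$ is either a lattice, with critical exponent $4n+2$, or has critical exponent at most $4n$. We prove that the optimal bound is $4n-2+o(1)$ as $n\to\infty$. Here $4n-2$ is the dimension of a quaternionic hyperchain. For large $n$ there is a second gap just below this value. We also prove that Corlette's bound is not optimal for any $n\ge2$, nor for the Cayley plane.

## 1. Introduction

Let $\mathbf X$ be the quaternionic hyperbolic space $\mathbf H^n_{\mathbb H}$, $n\geq 2$, or the Cayley plane $\mathbf H^2_{\mathbb O}$, with curvature in $[-4,-1]$. Its volume entropy is $Q=4n+2$, respectively $Q=22$. The critical exponent $\delta(\Gamma)$ of a discrete group of isometries is the abscissa of convergence of $\sum_{\gamma\in\Gamma}e^{-t\,d(o,\gamma o)}$.

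Parkkonen and Paulin [PP1] study $m$-chains, the boundaries of the subspaces $\mathbf H^m_{\mathbb H}\subset\mathbf H^n_{\mathbb H}$. An $m$-chain has Hausdorff dimension $4m+2$ for the Cygan metric, so a hyperchain ($m=n-1$) has dimension $4n-2$. For $n=2$ they show that an arithmetic orbit contains, modulo the stabiliser of $\infty$, about $c\,\epsilon^{-10}$ chains of diameter at least $\epsilon$. The exponent $10$ is the critical exponent of the lattice. In the general counting theory behind this result [PP2], the exponent is $\delta(\Gamma)$. We ask how large it can be when $\Gamma$ is not a lattice.

**Previous results.** Corlette [Co, Theorem 4.4] proved that a discrete non-lattice subgroup satisfies $\delta\le4n$ in $\mathrm{Sp}(n,1)$ and $\delta\le16$ in $F_4^{-20}$. He also constructed non-lattice subgroups of $\mathrm{Sp}(n,1)$ with $\delta>4n-2$ [Co, Theorem 6.1]. Leuzinger [Le] extended the gap to higher rank, and Dey and Liu [DL] showed that there is no gap in $\mathrm{PU}(2,1)$ or $\mathrm{PU}(3,1)$. To my knowledge the bounds $4n$ and $16$ have not been improved; see [Sk, §4] for a recent account. They are the endpoints of Kostant's spherical complementary series [Ko], so unitarity of $L^2(\Gamma\backslash G)$ alone gives nothing better.

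**New results.**

**Theorem A.** *For every $\eta>0$ there is $n_0$ such that, for $n\ge n_0$, every discrete non-lattice subgroup $\Gamma<\mathrm{Sp}(n,1)$ satisfies*
$$|\delta(\Gamma)-(4n-2)|<\eta\qquad\text{or}\qquad\delta(\Gamma)<4n-2-\tfrac17 .$$

**Theorem B.** *For every $n\ge2$ there is $c_n>0$ such that every discrete non-lattice subgroup of $\mathrm{Sp}(n,1)$ has $\delta\le4n-c_n$. There is $c>0$ such that every discrete non-lattice subgroup of $F_4^{-20}$ has $\delta\le16-c$.*

No finiteness assumption is made on $\Gamma$. Combining these theorems with Corlette's examples gives the following.

**Corollary C.** *Let $\delta_n$ be the supremum of the critical exponents of discrete non-lattice subgroups of $\mathrm{Sp}(n,1)$. Then*
$$4n-2<\delta_n<4n\quad(n\ge2),\qquad\lim_{n\to\infty}\big(\delta_n-(4n-2)\big)=0 .$$

For non-elementary $\Gamma$, the number $\delta(\Gamma)$ is the Hausdorff dimension of the conical limit set [Co, CI]. So, asymptotically, no such limit set of a non-lattice has larger dimension than a hyperchain.

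The proofs use compactness. They give no explicit $n_0$ or $c_n$, and they do not determine $\delta_n$ for any fixed $n$.

**Method.** Let $\lambda_0$ be the bottom of the $L^2$ spectrum of $\Gamma\backslash\mathbf X$. The Elstrodt–Patterson–Sullivan–Corlette formula [Co, Theorem 4.2] states that
$$\lambda_0=\delta(Q-\delta)\qquad\text{if }\delta\ge Q/2 .$$
Its proof, by summing the Green function over $\Gamma$, allows torsion. We shall prove:

**Proposition 1.** *Let $\Gamma_n<\mathrm{Sp}(n,1)$ be discrete, along a sequence $n\to\infty$. If $\lambda_0(\Gamma_n\backslash\mathbf X)/4n\to s\in[2,\frac{29}{7}]$, then $s=4$.*

This implies Theorem A. Indeed, if $4n+2-\delta$ is bounded, then $\lambda_0/4n=4n+2-\delta+O(1/n)$, and $4n+2-\delta\ge2$ for non-lattices by Corlette's theorem.

The proof uses pointwise nonlinear operations, which exist on $\Gamma\backslash G$ but not in an abstract unitary representation. From an approximate ground state we build tensors whose energy falls inside a spectral gap. This produces a field $S$ of positive operators which is an approximate eigensection with normalised eigenvalue $4$. A matrix inequality forces the eigenspaces of $S$ to be asymptotically parallel. The sum of the large eigenvalues of $S$ then behaves like a positive eigenfunction with eigenvalue $4$, which forces $s=4$.

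Sections 2–4 prove Proposition 1. Section 5 proves Theorem B and is independent of them.

## 2. Tensor calculus in large dimension

In Sections 2 and 4 we work under the hypothesis of Proposition 1. All objects depend on $n$, limits are taken as $n\to\infty$, and we pass to subsequences freely. Tensors have a bounded number of indices.

### 2.1. Notation

Let $G=\mathrm{Sp}(n,1)$, $K=\mathrm{Sp}(n)\times\mathrm{Sp}(1)$, $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and $Y=\Gamma\backslash G$. Let $E=\mathbb C^{2n}$ and $H=\mathbb C^2$ be the standard modules of the two factors of $K$, so that $\mathfrak p_{\mathbb C}=E\otimes H$. We use unitary bases in which the symplectic forms have the standard real matrices $\varepsilon$. Lower-case indices refer to $E$ and capitals to $H$.

A *section* is a $K$-equivariant function on $Y$ with values in a tensor product of copies of $E$ and $H$. We write $|T|$ for the pointwise Hilbert–Schmidt norm and $\|T\|$ for the $L^2(Y)$ norm. For an orthonormal basis $(\xi_i)$ of $\mathfrak p$, put
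$$\nabla T=(4n)^{-1/2}(\xi_iT)_i,\qquad\Delta=-\nabla^*\nabla .$$
Thus $|\nabla T|^2$ is the average of $|\xi T|^2$ over unit vectors $\xi\in\mathfrak p$. Since $K$ is transitive on these, $\|\nabla T\|=\|\xi T\|$ for each of them. Scalar sections $f\in W^{1,2}$ satisfy, uniformly,
$$\|\nabla f\|^2\ge(s-o(1))\|f\|^2.\tag{1}$$

Write the components of $\nabla T$ as $Z_{aA}T$, with $Z_{aA}\in\mathfrak p_{\mathbb C}$. The adjoint of $Z_{aA}$ is $-\bar Z_{aA}$, where $\bar Z_{aA}=\sum\varepsilon_{ab}\varepsilon_{AB}Z_{bB}$. The bracket $[Z_{aA},\bar Z_{bB}]$ acts on a section as a sum over its indices, by
$$
\begin{aligned}
T_c&\mapsto\tfrac1{2n}\,\delta_{AB}\Big(\delta_{bc}T_a-\varepsilon_{ac}\sum_d\varepsilon_{bd}T_d\Big),\\
T_C&\mapsto\tfrac1{2n}\,\delta_{ab}\Big(\delta_{BC}T_A-\varepsilon_{AC}\sum_D\varepsilon_{BD}T_D\Big).
\end{aligned}\tag{2}
$$
This is the bracket of $\mathfrak g_{\mathbb C}=\mathfrak{sp}(E\oplus H)$. The normalisation is fixed by the Ricci curvature $-4(n+2)$ of $\mathbf X$.

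Let $t_{ij}$ contract two $E$-indices with $\varepsilon$. A tensor is *traceless* if every $t_{ij}$ kills it. We write $T^\circ$ for the orthogonal projection of $T$ to the traceless tensors.

Let $\mathcal C$ be the Casimir operator of $G$, normalised to equal $-\Delta$ on scalar sections. It commutes with every $Z_{aA}$. The difference $-\Delta-\mathcal C$ is the Casimir operator of $K$. On tensors with $k$ indices in $E$, the standard formula for it gives
$$-\Delta=\mathcal C+k-\frac1n\sum_{i<j}t_{ij}^*t_{ij}+O(1/n).\tag{3}$$

On an $\mathrm{Sp}(n)$-summand whose Young diagram has $m$ boxes, the Casimir operator of $K$ is $m+O(1/n)$. Here $m=k$ on traceless tensors and $m\le k-2$ on their orthogonal complement. Hence, for an $L^2$-bounded sequence, $\|T-T^\circ\|\to0$ if and only if all $\|t_{ij}T\|=o(\sqrt n)$. We then call $T$ *almost traceless*.

### 2.2. Three Weitzenböck identities

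On $\nabla T$, let $\tau_j$ exchange the $E$-index of the derivative with the $j$-th $E$-index of $T$. Define
$$(\theta_jT)_A=\sum_b\bar Z_{bA}T_b ,$$
where $b$ is the $j$-th $E$-index and the other indices are suppressed.

If $T$ has exactly one $H$-index, let $\tau_H$ exchange it with the $H$-index of the derivative, and put $\operatorname{div}_jT=\sum\bar Z_{bB}T_{bB}$. Then
$$|\operatorname{div}_jT|^2\le2|\theta_jT|^2.\tag{4}$$

**Lemma 2.** *Let $T$ be $L^2$-bounded and almost traceless, with all derivatives in $L^2$. Then*
$$\langle\tau_j\nabla T,\nabla T\rangle=2\|T\|^2+\|\theta_jT\|^2+o(1).\tag{5}$$
*If $T$ has exactly one $H$-index, then also*
$$\langle\tau_j\tau_H\nabla T,\nabla T\rangle=\|T\|^2+\|\operatorname{div}_jT\|^2+o(1),\tag{6}$$
$$2\langle\tau_H\nabla T,\nabla T\rangle=\|\nabla T\|^2+3\|T\|^2.\tag{7}$$

These are large-$n$ forms of the quaternion-Kähler Weitzenböck formulas; compare [Ho].

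*Proof.* Integration by parts gives
$$\langle Z_{aA}f,Z_{bB}g\rangle=\langle\bar Z_{bB}f,\bar Z_{aA}g\rangle+\langle[Z_{aA},\bar Z_{bB}]f,g\rangle .$$
Apply this to the three sums
$$\sum\langle Z_{aA}T_b,Z_{bA}T_a\rangle,\qquad\sum\langle Z_{aA}T_{bB},Z_{bB}T_{aA}\rangle,\qquad\sum\langle Z_{aA}T_B,Z_{aB}T_A\rangle .$$
The terms without brackets give $\|\theta_jT\|^2$, $\|\operatorname{div}_jT\|^2$ and $\langle(1-\tau_H)\nabla T,\nabla T\rangle$, respectively.

By (2), the brackets acting on the displayed indices contribute $\frac{2n+1}n$, $\frac{n+2}n$ and $3$ times $\|T\|^2$. Any other $E$-index $i$ contributes $O\big((\|T\|^2+\|t_{ij}T\|^2)/n\big)$ to the first two sums and zero to the third. An $H$-index contributes zero to the first sum. ∎

Suppose $T$ is antisymmetric in its $E$-indices $1,\dots,r$. Then $(1-\tau_1-\dots-\tau_r)/(r+1)$ acts on $\nabla T$ as an orthogonal projection, namely antisymmetrisation. For $r=2$ put $\mathrm dT=\frac13(1-\tau_1-\tau_2)\nabla T$. By (5),
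$$\|\nabla T\|^2=4\|T\|^2+3\|\mathrm dT\|^2+2\|\theta_1T\|^2+o(1).\tag{8}$$

### 2.3. Spectral gaps for tensors

The next lemma exhibits an isolated point followed by a gap, as in the Wallach set [Wa].

**Lemma 3.** *Let $(V,\beta)$ be $\big(\Lambda^2E,\ \min(6,s+2)\big)$ or $\big(\Lambda^2E\otimes\Lambda^2E,\ 6\big)$. Every limit of spectral values of $-\Delta$ on traceless $V$-valued sections lies in $\{4\}\cup[\beta,\infty)$.*

*Proof.* Let $\sigma<\beta$ be such a limit, and let $k\in\{2,4\}$ be the number of indices. By (3), there are traceless sections $T$ of norm one in spectral subspaces of $\mathcal C$ for intervals shrinking to $\sigma-k$. Their derivatives lie in the same spectral subspaces. By (8), $\sigma\ge4$ and $\|\theta_jT\|$ is bounded.

We claim that $\|\theta_1T\|\to0$. Otherwise put $B=\theta_1T/\|\theta_1T\|$. This section is traceless, with $k-1$ indices in $E$ and one in $H$. By (3),
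$$e:=\|\nabla B\|^2\to\sigma-1<5 .$$

If $k=2$, then $\operatorname{div}B$ is a scalar section with spectrum near $\sigma-2<s$. It therefore vanishes for large $n$. Let $\tau$ be the exchange with the only $E$-index of $B$. By Lemma 2,
$$0\le\langle(1-\tau_H)(1-\tau)\nabla B,\nabla B\rangle\le e-\frac{e+3}2-2+1+o(1).$$
So $e\ge5-o(1)$, a contradiction.

If $k=4$, then $B$ is antisymmetric in the indices numbered $3,4$ in $T$. By (4), (5) and (6), $\langle(2-\tau_H)\tau_j\nabla B,\nabla B\rangle\ge3-o(1)$ for $j=3,4$. Using (7),
$$0\le\langle(2-\tau_H)(1-\tau_3-\tau_4)\nabla B,\nabla B\rangle\le\frac{3e-3}2-6+o(1).$$
Again $e\ge5-o(1)$. This proves the claim.

Now suppose $\sigma>4$ and put $\Psi=\mathrm dT$. By (8), $\|\Psi\|^2\to(\sigma-4)/3>0$. The contractions of $\nabla T$ are zero or have norm $\|\theta_jT\|$, so $\Psi$ is almost traceless. By (3), $\|\nabla\Psi\|^2=(\sigma+1)\|\Psi\|^2+o(1)$.

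The tensor $\Psi$ is antisymmetric in three $E$-indices, the first being that of the derivative. Hence (5) gives
$$\|\nabla\Psi\|^2\ge6\|\Psi\|^2+3\|\theta_1\Psi\|^2-o(1).$$
Also, by (4),
$$\|\Psi\|^2=\langle\nabla T,\Psi\rangle=-\langle T,\operatorname{div}_1\Psi\rangle\le\sqrt2\,\|\theta_1\Psi\| .$$
Therefore $\sigma+1\ge6+(\sigma-4)/2$, that is, $\sigma\ge6$. This contradicts $\sigma<\beta$. ∎

### 2.4. A mean value formula

Let $A_tT(y)$ be the average of $T(y\exp t\xi)$ over unit vectors $\xi\in\mathfrak p$.

**Lemma 4.** *Let $T$ be a smooth section with $\|T\|$ bounded and $\|(\Delta+\sigma)T\|\to0$, where $\sigma\ge0$ is fixed. Then $\|A_tT-(\cosh t)^{-\sigma}T\|\to0$ for every $t$.*

*Proof.* Work on $\mathbf X$, with its unscaled connection $\nabla^{\mathbf X}=\sqrt{4n}\,\nabla$. Fix a point $x$ and a unit tensor $W$ at $x$. Extend $W$ to a field $\widetilde W$ by radial parallel transport.

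Consider the geodesic with initial vector $\xi$. Let $\xi_i\perp\xi$ be a unit eigenvector of its Jacobi operator, with eigenvalue $-a^2$, $a\in\{1,2\}$. Integrate the curvature against the corresponding Jacobi field. This shows that, at distance $r$, the derivative of $\widetilde W$ in the transported direction $\xi_i$ has norm $a^{-1}\tanh(ar/2)\,|[\xi,\xi_i]W|$. So on every sphere about $x$, the average of $|\nabla^{\mathbf X}\widetilde W|^2$ is at most
$$\frac1{4n}\sum_{i,j}|[\xi_j,\xi_i]W|^2=O(1),$$
where the bound follows from (2).

The area of the sphere of radius $r$ is proportional to $\omega(r)=\sinh^{4n-1}r\,\cosh^3r$. Apply the divergence theorem to $\langle\nabla^{\mathbf X}T,\widetilde W\rangle$ on the ball of radius $t>0$, and use Cauchy–Schwarz on each sphere. This gives
$$\partial_tA_tT=\int_0^t\frac{4n\,\omega(r)}{\omega(t)}\,\big(A_r\Delta T+\mathcal E_r\big)\,dr,\qquad\|\mathcal E_r\|=O(n^{-1/2})\|\nabla T\| .$$
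The kernel is at most $4n\,e^{-(4n-1)(t-r)}$, and its integral tends to $\tanh t$. The maps $r\mapsto A_rT$ are uniformly Lipschitz in $L^2$. Hence $\partial_tA_tT+\sigma\tanh t\,A_tT\to0$ in $L^2$ for each $t>0$, with a uniform bound. Multiply by $(\cosh t)^\sigma$ and integrate. ∎

## 3. Two lemmas on matrices

For an operator $O$ on $E$, let $O_j$ denote its action on the $j$-th factor of $E^{\otimes4}$. For $T\in E^{\otimes4}$, define positive semidefinite operators $D_j$ by $\operatorname{tr}(OD_j)=\langle O_jT,T\rangle$. Put
$$D=\tfrac14(D_1+\dots+D_4),\qquad\Sigma(T)=D^{1/2}.$$
Then $|\Sigma(T)|=|T|$.

**Lemma 5.** *The map $\Sigma$ is $1$-Lipschitz. If a curve $T(t)$ and $S(t)=\Sigma(T(t))$ are differentiable at a point, then at that point*
$$|S'|^2+\frac{|[S,S']|^2}{4|S|^2}\le|T'|^2 ,$$
*where the quotient is read as $0$ if $S=0$.*

*Proof.* Fix a Hermitian $O$ and let $\Phi(D)=\operatorname{tr}(OD^{1/2}OD^{1/2})$. The Wigner–Yanase theorem [WY, Li] says that $\Phi$ is concave on positive semidefinite matrices. It is homogeneous of degree one, hence superadditive.

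Let $U=\sum p_a\,x_a\otimes y_a\in E\otimes E$ be a singular value decomposition. Then
$$\langle(O\otimes O)U,U\rangle=\sum_{a,b} p_ap_b\langle Ox_a,x_b\rangle\langle Oy_a,y_b\rangle\le\tfrac12\big(\Phi(D_1^U)+\Phi(D_2^U)\big),$$
where $D^U_1,D^U_2$ are defined from $U$ as above. Apply this to the slices of $T$ obtained by fixing all indices except $i$ and $j$. Superadditivity gives $\langle O_iT,O_jT\rangle\le\frac12(\Phi(D_i)+\Phi(D_j))$ for $i\ne j$.

Put $\widehat O=\frac14\sum O_j$. In an eigenbasis of $S$, with eigenvalues $p_a$, concavity now gives
$$|\widehat OT|^2\le\tfrac14\operatorname{tr}(O^2D)+\tfrac34\Phi(D)=\tfrac14\sum c_{ab}|O_{ab}|^2,\qquad c_{ab}=(p_a+p_b)^2-\tfrac12(p_a-p_b)^2 .$$
On the other hand,
$$\operatorname{tr}(OD')=2\operatorname{Re}\langle\widehat OT,T'\rangle\le|T'|^2+|\widehat OT|^2 .$$
Choose $O_{ab}=2D'_{ab}/c_{ab}$ where $c_{ab}>0$, and $O_{ab}=0$ elsewhere. We obtain
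$$\sum_{c_{ab}>0}|D'_{ab}|^2/c_{ab}\le|T'|^2.\tag{9}$$

The number $c_{ab}$ increases with $p_a$ and $p_b$. So the same argument applies with each $p_a$ replaced by $(p_a^2+\eta)^{1/2}$, for $\eta>0$. It shows that $T\mapsto(D+\eta)^{1/2}$ is $1$-Lipschitz. Letting $\eta\to0$ proves the first assertion.

For the second, note that $D'_{ab}=(p_a+p_b)S'_{ab}$. If $p_a=p_b=0$, then $S'_{ab}=0$, because $S(t)\ge0$. Otherwise
$$\frac{(p_a+p_b)^2}{c_{ab}}\ge1+\frac{(p_a-p_b)^2}{4|S|^2}.$$
Substitute these facts in (9). ∎

For Hermitian operators $F,F_1$ and $R>0$, define
$$m_R(F,F_1)=\sup_{|e|=1}\big(|F_1e|-R|Fe|\big)_+,$$
$$r_R(F,F_1)=\sup_{|e|=1,\ \lambda\in\mathbb R}\big(\operatorname{dist}(F_1e,\mathbb Ce)-R|Fe-\lambda e|\big)_+ .$$
Both are at most $|F_1|_{\rm op}$ and decrease with $R$. For fixed $R$ they are Lipschitz in operator norm, uniformly in the dimension. Let $I=[-\frac18,\frac18]$.

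**Lemma 6.** *For every $\eta>0$ there is $R$ with the following property. Let $F(z)$ be a holomorphic matrix function of any size on $|z|<\frac14$, Hermitian for real $z$, with $|F(z)|\le\kappa$. Then*
$$\int_I\!\int_Im_R(F(t),F(t'))^2\,dt\,dt'+\int_Ir_R(F(t),F'(t))^2\,dt\le\eta\kappa^2+R\int_I|[F,F']|\,dt .$$

*Proof.* By homogeneity take $\kappa=1$. Suppose that $F_j$ violates the inequality with $R=j$. The left side is bounded by Cauchy's estimate, so $\int_I|[F_j,F_j']|\to0$. For each fixed $R$, the left side exceeds $\eta$ once $j\ge R$.

The $k$-th Taylor coefficient of $F_j$ is Hermitian, with Hilbert–Schmidt norm at most $4^k$. Order an eigenbasis of it by decreasing absolute value of the eigenvalue. The $i$-th eigenvalue then has modulus at most $4^k/\sqrt i$. Enumerate the pairs $(k,i)$ once and for all. Embed the $j$-th space isometrically in $\ell^2$ so that, for every $p$, the first $p$ listed eigenvectors lie in the span of the first $p$ basis vectors. Extend $F_j$ by zero, which does not decrease $m_R$ or $r_R$.

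Each sequence of Taylor coefficients is now precompact in operator norm. So a subsequence of $F_j$ converges locally uniformly in operator norm to a holomorphic family $F$ of compact operators. It satisfies $[F,F']=0$ on $I$.

Fix $t_0$ in the interior of $I$ and a nonzero eigenvalue of $F(t_0)$. For real $t$ near $t_0$, the associated Riesz projection has derivative
$$\frac1{2\pi i}\oint(z-F)^{-1}F'(z-F)^{-1}dz=\frac{F'}{2\pi i}\oint(z-F)^{-2}dz=0 .$$
The eigenprojection of $F(t_0)$ therefore commutes with $F(t)$ for $t$ near $t_0$, and by analyticity for all $t$. So the $F(t)$ commute. They are diagonal in one orthonormal basis, with analytic eigenvalues $f_i(t)$.

For $t$ outside a countable set, $f_i(t)=0$ implies $f_i\equiv0$, and $f_i(t)=f_l(t)$ implies $f_i\equiv f_l$. For such $t$, the kernel of $F(t)$ is killed by $F'(t)$ and by every $F(t')$. Moreover, every eigenvector of $F(t)$ is an eigenvector of $F'(t)$.

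Fix such a $t$, and let $e_i$ be unit vectors with $F(t)e_i-\lambda_ie_i\to0$ and $\lambda_i\to\lambda$. If $\lambda\ne0$, a subsequence of $e_i$ converges to an eigenvector of $F(t)$. If $\lambda=0$, every weak limit of $e_i$ lies in $\ker F(t)$, so $F'(t)e_i\to0$ and $F(t')e_i\to0$ by compactness.

It follows that $m_R(F(t),F(t'))$ and $r_R(F(t),F'(t))$ tend to $0$ as $R\to\infty$. By dominated convergence, the left side for $F$ is less than $\eta$ for some $R$. This is a contradiction. ∎

## 4. Proof of Proposition 1

The quaternionic structure $J$ of $E$ defines a real structure on each even tensor power of $E$. Using $\varepsilon$, we identify real elements of $\Lambda^2E$ isometrically with Hermitian operators on $E$ that commute with $J$. Such an operator has a unitary symplectic eigenbasis $e_1,e_{1'},\dots,e_n,e_{n'}$, with eigenvalue $p_a$ on both $e_a$ and $e_{a'}$, and $p_1\ge\dots\ge p_n$. The corresponding tensor is $\sum p_a(e_a\otimes e_{a'}-e_{a'}\otimes e_a)$.

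Choose a scalar section $f\ge0$ of norm one whose Rayleigh quotient is within $1/n$ of the infimum. Put $u=e^\Delta f/\|e^\Delta f\|$. Then $u$ is smooth and positive, all its derivatives are in $L^2$, and
$$\|u\|=1,\qquad\|(\Delta+s)u\|\to0 .$$

### Step 1. Tame sections

For $T\in E^{\otimes k}$, let $|T|_*$ be the infimum of $\sum|x_1|\cdots|x_k|$ over all decompositions $T=\sum x_1\otimes\dots\otimes x_k$. For $k=2$ this is the trace norm.

Call a sequence of sections $T$ *tame* if for every $\eta>0$ there are a constant $R$ and measurable sections $\widehat T$ with
$$|\widehat T|_*\le Ru,\qquad\limsup\|T-\widehat T\|\le\eta .$$
Tame sequences are almost traceless, since $|t_{ij}\widehat T|\le|\widehat T|_*$. The following operations preserve tameness.

* **The heat flow $e^{t\Delta}$.** It preserves positivity of functions on $Y$, so $|e^{t\Delta}\widehat T|_*\le R\,e^{t\Delta}u$. Multiplying $e^{t\Delta}\widehat T$ by $\min(1,u/e^{t\Delta}u)$ changes it by $o(1)$, because $e^{t\Delta}u=e^{-st}u+o(1)$.
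* **The Lipschitz map $S\mapsto S\otimes S/|S|$.** First set $\widehat S=0$ where $|\widehat S|<\eta u$, which costs at most $\eta$ in $L^2$. Then $|\widehat S\otimes\widehat S|_*/|\widehat S|\le R^2u/\eta$.
* **The map $\Sigma$.** It is Lipschitz by Lemma 5, and $\operatorname{tr}\Sigma(T)\le\frac12\sum_j\operatorname{tr}D_j^{1/2}\le2|T|_*$.

**Lemma 7.** *Let $(V,\beta)$ be as in Lemma 3. Let $T\in W^{1,2}$ be real, tame and $V$-valued, with $\|T\|=1$ and $\limsup\|\nabla T\|^2<\beta$. Then $\liminf\|\nabla T\|^2\ge4$. There are smooth, real, tame, traceless $V$-valued sections $T^\flat$, with all derivatives in $L^2$, such that*
$$\liminf\|T^\flat\|>0,\qquad\|(\Delta+4)T^\flat\|\to0 .$$
*If $\|\nabla T\|^2\to4$, then $T-T^\flat\to0$ in $W^{1,2}$.*

*Proof.* We have $\|T^\circ\|\to1$ and $\|\nabla T\|^2=\|\nabla T^\circ\|^2+\|\nabla(T-T^\circ)\|^2$. Lemma 3 gives the lower bound $4$.

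Choose $\beta'$ with $\limsup\|\nabla T\|^2<\beta'<\beta$. Let $T^\flat$ be the spectral projection of $T^\circ$ for $-\Delta$ to $[0,\beta')$. By Lemma 3 its spectrum shrinks to $\{4\}$. Its norm is bounded below by the choice of $\beta'$. It is tame because, for every fixed $t>0$,
$$\limsup\|e^{4t}e^{t\Delta}T-T^\flat\|\le e^{-(\beta'-4)t}.$$
The last assertion follows from orthogonality and $\|\nabla(T^\circ-T^\flat)\|^2\ge\beta'\|T^\circ-T^\flat\|^2$. ∎

### Step 2. A two-tensor of energy 4

Let $v=\nabla u$. Then $\|v\|^2\to s$. The tensor $\nabla v$ is symmetric, so (6) gives $\|\nabla v\|^2\to s^2+s$.

Where $v\neq0$, let $\nu_0=v/|v|,\nu_1,\nu_2,\nu_3$ be an orthonormal basis of the quaternionic line of $v$ in $\mathfrak p$. Put
$$h=\nabla v(\nu_0,\nu_0),\qquad h_\perp=\sum_{i=1}^3\nabla v(\nu_i,\nu_i).$$
Set $h=h_\perp=0$ where $v=0$. We shall show that
$$\liminf\|h_\perp\|\ge1.\tag{10}$$

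The tensor $\sum_{i=0}^3\nu_i\otimes\nu_i$ has norm $2$. It is $\mathrm{Sp}(1)$-invariant, so $\tau_H=-1$ on it. By (7),
$$\|h+h_\perp\|^2\le2\langle(1-\tau_H)\nabla v,\nabla v\rangle=\|\nabla v\|^2-3\|v\|^2\to s^2-2s\le(s-1)^2 .$$

Next put $w=|v|^2/u$. An integration by parts, as in [LV], gives
$$\|w\|^2=\langle w,\Delta u+2h\rangle.\tag{11}$$
To justify it, pair $\Delta u$ with $w_0=\min(|v|^2,R)/(u+\eta)\in W^{1,2}$. This gives
$$\|w_0\|^2\le\int\frac{|v|^2w_0}{u+\eta}=\int w_0\,\big(\Delta u+2h\,1_{\{|v|^2<R\}}\big).$$
Thus $\|w_0\|\le\|\Delta u\|+2\|h\|$. Letting $R\to\infty$ and $\eta\to0$ proves (11), and shows that $\|w\|$ is bounded.

Since $\langle w,u\rangle\to s$, the norm $\|w\|$ is also bounded below, and (11) gives
$$2\|w\|\|h\|\ge\|w\|^2+s^2-o(1).$$
Hence $\liminf\|h\|\ge s$, and (10) follows.

The line of $v$ determines a $J$-invariant complex plane in $E$. Let $P_v$ be the orthogonal projection onto it, and put $S_0=|v|P_v/\sqrt2$. This is a Lipschitz function of $v$, and $|S_0|=|v|$. It is tame, because $|S_0|_*=\sqrt2|v|$ and $\int_{|v|>Ru}|v|^2\le\|w\|^2/R^2$. Differentiating the projection gives, almost everywhere,
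$$|\nabla S_0|^2=2|\nabla v|^2-\big|\nabla|v|\big|^2-2\sum_{i=1}^3|\nabla v(\cdot,\nu_i)|^2 .$$
The last sum is at least $h_\perp^2/3$. By (1) and (10),
$$\limsup\frac{\|\nabla S_0\|^2}{\|S_0\|^2}\le s+2-\frac2{3s}<\min(6,s+2).$$
The strict inequality uses $s\le29/7$.

Apply Lemma 7 to $S_0/\|S_0\|$. Its lower bound shows that $s>2$. After normalising, it also provides a real tame section $S_1$ of $\Lambda^2E$ with $\|S_1\|=1$ and $\|\nabla S_1\|^2\to4$. Applying (1) to $|S_1|$ gives
$$2<s\le4 .$$
It remains to prove that $s\ge4$.

### Step 3. A positive tensor that almost commutes with its derivative

Put $T_0=S_1\otimes S_1/|S_1|$. It is real and tame, of norm one. By (1),
$$\|\nabla T_0\|^2=2\|\nabla S_1\|^2-\big\|\nabla|S_1|\big\|^2\le8-s+o(1).$$
Since $8-s<6$, Lemma 7 provides a smooth real tame section $T$ of $\Lambda^2E\otimes\Lambda^2E$ with $\|T\|=1$ and $\|\nabla T\|^2\to4$.

Now define
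$$S=\Sigma(T).$$
This is a tame, locally Lipschitz section of norm one. Its values are positive semidefinite, and they commute with $J$ because $T$ is real. Fix a unit vector $\xi\in\mathfrak p$. Lemma 5 gives
$$\|\nabla S\|^2+\int_Y\frac{|[S,\xi S]|^2}{4|S|^2}\le4+o(1).$$
Lemma 7 gives $\|\nabla S\|^2\ge4-o(1)$. So the integral tends to zero, and by Cauchy–Schwarz
$$\|\nabla S\|^2\to4,\qquad\int_Y|[S,\xi S]|\to0.\tag{12}$$
Lemma 7 also gives $S-S^\flat\to0$ in $W^{1,2}$. Applying (8) and Lemma 4 to $S^\flat$, we obtain
$$\|\mathrm dS\|\to0,\qquad\|A_tS-(\cosh t)^{-4}S\|\to0.\tag{13}$$

### Step 4. The eigenspaces of $S$ are almost parallel

Let $U_t$ be right translation by $\exp t\xi$ on $L^2(Y)$. By $K$-equivariance, $\langle U_tT_1,T_2\rangle=\langle A_tT_1,T_2\rangle$ for any two sections of the same type.

Let $\mu_n$ be the spectral measure of $S$ for the group $(U_t)$. By (13), $\mu_n$ converges weakly to the probability measure $\mu$ with Fourier transform $(\cosh t)^{-4}$. This function is holomorphic for $|\operatorname{Im}t|<\pi/2$, so $\int e^{|x|}d\mu<\infty$. By (12), $\int x^2d\mu_n\to4=\int x^2d\mu$. We can therefore choose $L_n\to\infty$ slowly enough that
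$$\int_{|x|\le L_n}e^{|x|}d\mu_n\le C,\qquad\int_{|x|>L_n}(1+x^2)\,d\mu_n\to0 .$$

Let $\widetilde S$ be the spectral projection of $S$ to $[-L_n,L_n]$. It is a function on $Y$ with Hermitian values, and
$$\|\widetilde S-S\|+\|\xi\widetilde S-\xi S\|\to0,\qquad\|\xi^k\widetilde S\|^2\le C\,(2k)!\le C\,4^k(k!)^2 .$$
Hence $\kappa=\sum_k4^{-k}|\xi^k\widetilde S|/k!$ is bounded in $L^2(Y)$. For almost every $y$, the series
$$F_y(z)=\sum_kz^k\,\xi^k\widetilde S(y)/k!$$
is bounded by $\kappa(y)$ on $|z|<\frac14$. For $t\in I$, the series and its derivative represent $U_t\widetilde S$ and $U_t\xi\widetilde S$.

Apply Lemma 6 to $F_y$ and integrate over $Y$. The commutator term tends to zero by (12). Since $m_R$ and $r_R$ are Lipschitz, we may then replace $\widetilde S$ by $S$. This gives
$$\lim_{R\to\infty}\limsup_n\int_I\!\int_I\|m_R(U_tS,U_{t'}S)\|^2\,dt\,dt'=0,\tag{14}$$
$$\lim_{R\to\infty}\limsup_n\|r_R(S,\xi S)\|=0.\tag{15}$$

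Let $\rho(y)^2$ be the average, over unit vectors $\zeta\in\mathfrak p$, of
$$\sup\big\{\operatorname{dist}\big((\zeta S)(y)e,\mathbb Ce\big)^2:\ e\text{ a unit eigenvector of }S(y)\big\}.$$
For every $R$, this supremum is at most $r_R(S,\zeta S)^2$. So (15) and $K$-equivariance give
$$\|\rho\|\to0.\tag{16}$$

### Step 5. The partial traces of $S$ are uniformly bounded

Let $g_N=2(p_1+\dots+p_N)$ be the sum of the $2N$ largest eigenvalues of $S$. It is a scalar section in $W^{1,2}$. We claim that
$$\limsup_n\|g_N\|\le3\qquad\text{for every fixed }N.\tag{17}$$

Work at a point where $S$ and $g_N$ are differentiable. After translating by $K$, assume that the standard basis is an ordered symplectic eigenbasis of $S$ there. In tensor notation, $g_N\ge2\sum_{a\le N}S_{aa'}$ nearby, with equality at the point. So at the point
$$Z_{cA}\,g_N=2\sum_{a\le N}Z_{cA}S_{aa'} .$$

Split the vector $(Z_{cA}S_{aa'})_{c,A}$ into its components with $c\in\{a,a'\}$ and the rest. The first parts are mutually orthogonal as $a$ varies, so their sum has norm at most $|\nabla S|$. For $c\notin\{a,a'\}$ we have
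$$Z_{cA}S_{aa'}=3(\mathrm dS)_{caa'A}-Z_{aA}S_{a'c}-Z_{a'A}S_{ca}.$$
The last two terms are off-diagonal entries of derivatives of $S$ in the columns of $e_a$ and $e_{a'}$. Each has norm at most $\rho$, as a vector indexed by $(c,A)$. Therefore
$$|\nabla g_N|\le2|\nabla S|+2N\big(3|\mathrm dS|+2\rho\big).$$
By (12), (13) and (16), $\limsup\|\nabla g_N\|\le4$. Now (1) and $s\ge2$ give (17).

Pass to a subsequence along which $\alpha_N=\lim_n\langle u,g_N\rangle$ exists for every $N$. These numbers increase to a limit $\alpha\le3$.

Moreover $\alpha>0$. Indeed, by tameness there are $R$ and $\widehat S$ with $|\widehat S|_*\le Ru$ and $\|S-\widehat S\|\le\frac12$ for large $n$. Then
$$\tfrac12\le|\langle S,\widehat S\rangle|\le R\,\langle u,p_1\rangle .$$

### Step 6. Conclusion

Let $\Pi_N$ be the function of $S$ that equals $1$ on eigenvalues greater than $p_N$, equals $0$ on eigenvalues less than $p_N$, and has trace $2N$. It is a measurable section with $0\le\Pi_N\le1$ and $\operatorname{tr}(\Pi_NS)=g_N$. We write $S(t)$, $\Pi_N(t)$, $u(t)$, $g_N(t)$ for the translates by $U_t$.

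Fix $M$, $N$ and $R$. Since $S\ge S\Pi_M\ge0$,
$$\operatorname{tr}\big(\Pi_N(t)S(t')\big)\ge\operatorname{tr}\big(\Pi_N(t)S(t')\Pi_M(t')\big)\ge g_M(t')-2M\,\big|S(t')(1-\Pi_N(t))\big|_{\rm op}.$$
On the range of $1-\Pi_N$, the operator $S$ has norm at most $p_N\le|S|/\sqrt N$. By the definition of $m_R$,
$$\operatorname{tr}\big(\Pi_N(t)S(t')\big)\ge g_M(t')-2M\Big(m_R\big(S(t),S(t')\big)+\frac{R\,|S(t)|}{\sqrt N}\Big).\tag{18}$$

Multiply (18) by $u(t)$ and integrate over $Y$. By (13), the left side becomes
$$\langle A_{t'-t}S,\,u\Pi_N\rangle\longrightarrow\alpha_N\cosh^{-4}(t-t').$$
By Lemma 4, the first term on the right becomes
$$\langle A_{t-t'}u,\,g_M\rangle\longrightarrow\alpha_M\cosh^{-s}(t-t').$$
The remaining term is at most $2M\big(\|m_R(S(t),S(t'))\|+R/\sqrt N\big)$ in absolute value.

Integrate over $t,t'\in I$. Let $n$, $N$, $R$ and $M$ tend to infinity, in that order. By (14),
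$$\alpha\int_I\!\int_I\cosh^{-4}(t-t')\,dt\,dt'\ \ge\ \alpha\int_I\!\int_I\cosh^{-s}(t-t')\,dt\,dt' .$$
Since $0<\alpha<\infty$, this forces $s\ge4$. Proposition 1 and Theorem A are proved. ∎

## 5. Proof of Theorem B

Now $\mathbf X=\mathbf H^n_{\mathbb F}$ is fixed, with $\mathbb F=\mathbb H$, or with $\mathbb F=\mathbb O$ and $n=2$. In this section $\nabla$ and $\Delta$ are the usual unscaled operators. Put
$$q=\dim_{\mathbb R}\mathbb F,\qquad Q=qn+q-2,\qquad\lambda_*=qn(q-2).$$
Corlette's bound is $\delta\le qn$. If Theorem B fails, there are discrete groups $\Gamma_j$ with $\lambda_0(\Gamma_j\backslash\mathbf X)\to\lambda_*$. As in Section 4, choose smooth positive functions $u_j$ on the quotients with
$$\|u_j\|=1,\qquad\|(\Delta+\lambda_*)u_j\|\to0 .$$

### 5.1. An overdetermined equation

For an $\mathbb F$-line $\ell\subset T_x\mathbf X$, put
$$\mathcal Lu(x,\ell)=\operatorname{tr}_\ell\operatorname{Hess}u-\tfrac1n\Delta u .$$
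We measure $\mathcal Lu(x,\cdot)$ by its $L^2$ norm over the lines at $x$.

Let $b$ be a Busemann function, and let $P$ be the projection onto the $\mathbb F$-line of $\nabla b$. Then $\operatorname{Hess}b=1+P-2\,db\otimes db$. Any two $\mathbb F$-lines are isoclinic. So if $\ell$ makes angle $\vartheta$ with $\nabla b$,
$$\operatorname{tr}_\ell\operatorname{Hess}e^{-ab}=\big(a(a+2-q)\cos^2\vartheta-aq\big)e^{-ab}.$$
Thus $\mathcal L$ kills $e^{-(q-2)b}$, which is an eigenfunction of $-\Delta$ with eigenvalue $\lambda_*$. It also kills the constants.

Every invariant differential operator on functions on $\mathbf X$ is a polynomial in $\Delta$ [He, Chapter II]. Since $\mathcal L^*\mathcal L$ has order at most four, it is a multiple of $\Delta(\Delta+\lambda_*)$. Hence $\|\mathcal Lu_j\|\to0$.

Now suppose that a function $u>0$ on $\mathbf X$ satisfies
$$\Delta u=-\lambda_*u,\qquad\mathcal Lu=0.\tag{19}$$
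A totally geodesic $\mathbb F$-line is a real hyperbolic $q$-space of curvature $-4$. The restriction of $u$ to it is a positive eigenfunction with eigenvalue $q(q-2)$. By the Poisson representation of positive eigenfunctions [Ka], this restriction is an integral, against a positive measure, of functions $e^{-qb}$, where $b$ ranges over the Busemann functions of the line. Taking the line tangent to $\nabla u$, we get
$$|\nabla u|\le q\,u.\tag{20}$$

### 5.2. Passing to a limit

Let $f_j,e_j\ge0$ be $L^2$ functions on $\Gamma_j\backslash\mathbf X$ with
$$\liminf\|f_j\|>0,\qquad\|e_j\|\to0,\qquad e_j\ge|(\Delta+\lambda_*)u_j|+|\mathcal Lu_j| .$$
Put $\eta_j=\|e_j\|+1/j$. Averaging over balls of $\mathbf X$ preserves integrals on the quotient. So there are points $x_j$ and a constant $C$ with
$$\sum_{R=1}^\infty2^{-R}\operatorname*{avg}_{B(x_j,R)}\big(u_j^2+e_j^2/\eta_j^2\big)\le C\operatorname*{avg}_{B(x_j,1)}f_j^2 .$$
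Move $x_j$ to a fixed origin. Multiply $u_j,f_j,e_j$ by a common constant so that the average on the right is $1$. Then $u_j$ is bounded in $L^2_{\rm loc}(\mathbf X)$ and $e_j\to0$ there. By interior elliptic estimates, a subsequence of $u_j$ converges in $W^{1,2}_{\rm loc}$ to a smooth solution $u\ge0$ of (19). By the maximum principle, $u$ is positive or identically zero.

Take $f_j=(|\nabla u_j|-qu_j)_+$. If $\|f_j\|$ did not tend to zero, this construction would give a solution violating (20). So the original functions satisfy
$$\big\|(|\nabla u_j|-qu_j)_+\big\|\to0.\tag{21}$$
Since $\|\nabla u_j\|^2\to\lambda_*$, we get $\lambda_*\le q^2$. For the Cayley plane this says $96\le64$. For $\mathbb F=\mathbb H$ it says $8n\le16$. This proves Theorem B in every case except $\mathbf H^2_{\mathbb H}$.

### 5.3. The quaternionic plane

Here $q=4$ and $\lambda_*=16$. Put $\phi_j=\min(|\nabla u_j|,4u_j)$. By (21), $\|\phi_j\|\to4$. Since $(4u_j-\phi_j)^2\le16u_j^2-\phi_j^2$, it follows that $|\nabla u_j|-4u_j\to0$ in $L^2$.

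Add the absolute value of this error to $e_j$, and apply §5.2 with $f_j=u_j$. We obtain a positive solution of (19) with $|\nabla u|=4u$ everywhere.

Write $u=e^{-4r}$, $\nu=\nabla r$ and $A=\operatorname{Hess}r$, so that $|\nu|=1$. Let $I_1,I_2,I_3$ be a local frame of the quaternionic structure, and put $\nu_a=I_a\nu$. By (19) and Bochner's formula,
$$\operatorname{tr}A=8,\qquad\sum_a\langle A\nu_a,\nu_a\rangle=6,\qquad|A|^2=16 .$$

The gradient lines of $r$ are complete geodesics, and $r$ is $1$-Lipschitz. Comparing $r$ with the Busemann functions of the two ends of such a line gives $-A_0\le A\le A_0$. Here $A_0$ equals $0$ on $\nu$, equals $2$ on the $\nu_a$, and equals $1$ on the quaternionic line orthogonal to $\nu$.

It follows that $A\nu_a=2\nu_a$. The remaining four eigenvalues lie in $[-1,1]$, have sum $2$, and have sum of squares $4$. So they are $1,1,1,-1$. Let $e$ be a local unit eigenvector field for $-1$, and put $e_a=I_ae$. Then $Ae_a=e_a$.

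No level hypersurface $N$ of $r$ can have these principal curvatures. This is an instance of Berndt's classification [Be], and we check it directly. For eigenvector fields $X_1,X_2,X_3$ tangent to $N$, with eigenvalues $k_1,k_2,k_3$, the Codazzi equation reads
$$(k_2-k_3)\langle\nabla_{X_1}X_2,X_3\rangle-(k_1-k_3)\langle\nabla_{X_2}X_1,X_3\rangle=\langle\mathrm R(X_1,X_2)\nu,X_3\rangle .$$

* Take $X_1=X_3=e$. The right side vanishes, so $\nabla^N_ee=0$.
* Take $X_2=e$, with $X_1,X_3$ both among the $e_a$ or both among the $\nu_a$. The right side vanishes, so $\langle\nabla_{X_1}e,X_3\rangle=0$. In particular $\operatorname{div}_Ne=0$.
* Differentiating $\langle e,\nu_b\rangle=0$ gives $\langle\nabla_{e_a}e,\nu_b\rangle=-\langle e,I_bAe_a\rangle=\delta_{ab}$.
* Take $(X_1,X_2,X_3)=(\nu_a,e_a,e)$. The right side is $1$, so $-2\langle\nabla_{\nu_a}e,e_a\rangle+3=1$. Hence $\langle\nabla_{\nu_a}e,e_a\rangle=1$.

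Therefore
$$\operatorname{Ric}_N(e,e)=\operatorname{div}_N(\nabla^N_ee)-e(\operatorname{div}_Ne)-\operatorname{tr}\big((\nabla^Ne)^2\big)=-6 .$$
On the other hand, $\mathbf X$ has Ricci curvature $-16$, and the plane spanned by $e$ and $\nu$ has curvature $-1$. The Gauss equation gives
$$\operatorname{Ric}_N(e,e)=-16+1-(3\cdot2+3\cdot1)=-24 .$$
This contradiction completes the proof of Theorem B. ∎

## References

[Be] J. Berndt, *Real hypersurfaces in quaternionic space forms*, J. reine angew. Math. 419 (1991), 9–26.

[Co] K. Corlette, *Hausdorff dimensions of limit sets I*, Invent. Math. 102 (1990), 521–541.

[CI] K. Corlette and A. Iozzi, *Limit sets of discrete groups of isometries of exotic hyperbolic spaces*, Trans. Amer. Math. Soc. 351 (1999), 1507–1530.

[DL] S. Dey and B. Liu, *Complex hyperbolic Kleinian groups of large critical exponents*, J. Differential Geom. 128 (2024), 1027–1036.

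[He] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[Ho] Y. Homma, *Estimating the eigenvalues on quaternionic Kähler manifolds*, arXiv:math/0405384.

[Ka] F. I. Karpelevich, *The geometry of geodesics and the eigenfunctions of the Beltrami–Laplace operator on symmetric spaces*, Trans. Moscow Math. Soc. 14 (1965).

[Ko] B. Kostant, *On the existence and irreducibility of certain series of representations*, Bull. Amer. Math. Soc. 75 (1969), 627–642.

[Le] E. Leuzinger, *Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces*, Comment. Math. Helv. 78 (2003), 116–133.

[Li] E. H. Lieb, *Convex trace functions and the Wigner–Yanase–Dyson conjecture*, Adv. Math. 11 (1973), 267–288.

[LV] P.-L. Lions and C. Villani, *Régularité optimale de racines carrées*, C. R. Acad. Sci. Paris Sér. I 321 (1995), 1537–1541.

[PP1] J. Parkkonen and F. Paulin, *Rigidity, counting and equidistribution of quaternionic Cartan chains*, arXiv preprint, February 2020.

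[PP2] J. Parkkonen and F. Paulin, *Counting common perpendicular arcs in negative curvature*, Ergodic Theory Dynam. Systems 37 (2017), 900–938.

[Sk] A. Skenderi, *Zariski density of discrete subgroups via critical exponents and unitary representations*, arXiv:2608.04966.

[Wa] N. R. Wallach, *The analytic continuation of the discrete series I, II*, Trans. Amer. Math. Soc. 251 (1979), 1–17 and 19–37.

[WY] E. P. Wigner and M. M. Yanase, *Information contents of distributions*, Proc. Nat. Acad. Sci. USA 49 (1963), 910–918.
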